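\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\fT}{\mathfrak T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\spt}{spt}

\title[Cylindrical singularities in dimension 12]{Generic absence of nondegenerate singularities of minimizing hypersurfaces in dimension 12}
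\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that singularities of area-minimizing hypersurfaces modeled on cylinders over quadratic cones can be perturbed away in ambient dimension $12$. So can singularities whose tangent cone is unique and is a cylinder over a strictly stable, strictly minimizing regular cone. In ambient dimension $n+1>12$, all these singularities generically have zero $(n-11)$-dimensional measure.
\end{abstract}

\maketitle

\section{Introduction}

A smooth, closed, oriented $\Gamma^{n-1}\subset\R^{n+1}$ bounds an integral current of least mass. This current is smooth outside a set of dimension at most $n-7$, and singularities do occur once $n+1\geq 8$. The generic regularity conjecture predicts that they are removed by suitable small perturbations of $\Gamma$ or, for minimizers in a homology class, of the ambient metric.

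Hardt--Simon \cite{HS} and Smale \cite{Sma} proved this in ambient dimension $8$. Chodosh--Mantoulidis--Schulze proved it in dimensions $9$ and $10$ \cite{CMS}, and bounded the generic singular set in higher dimensions \cite{CMS2}. The best result to date is due to Chodosh--Mantoulidis--Schulze--Wang \cite{CMSW}: generic minimizers are smooth in dimension $11$, and in general their singular set has dimension at most $n-10-\epsilon_n$.

In dimension $12$ even the cylinder over the Simons cone has not been ruled out. Near $\cC_\circ\times\R^4$, with $\cC_\circ\subset\R^8$ quadratic, \cite[Theorem 1.4]{CMSW} bounds the dimension of the set of singular parameters in a one-parameter family by the larger of $4/(3+\Delta)$, where $\Delta\leq1$, and $3/3$. Both numbers would have to be less than $1$. We overcome both obstructions, and we also dispense with the integrability hypothesis of \cite{CMSW}.

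\begin{definition}\label{def:nd}
A \emph{nondegenerate cylinder} is a rotation of $\cC_\circ\times\R^k$, where $\cC_\circ$ is a nonflat minimizing hypercone that is smooth away from its vertex, strictly stable and strictly minimizing \cite{HS}. It is \emph{quadratic} if the link of $\cC_\circ$ is a product of two spheres. For a minimizing hypersurface $T$, let $\sing_*T$ be the set of singular points at which either
\begin{enumerate}
\item[(a)] the tangent cone is unique and is a nondegenerate cylinder, or
\item[(b)] every tangent cone is a quadratic cylinder.
\end{enumerate}
\end{definition}

All minimizing quadratic cones are strictly stable and strictly minimizing; see \cite{CMSW}. Uniqueness of the tangent cone is not assumed in (b).

\begin{theorem}[Plateau problem]\label{thm:plateau}
Let $n+1\geq12$ and let $\Gamma^{n-1}\subset\R^{n+1}$ be smooth, closed and oriented. There are arbitrarily $C^\infty$-small perturbations $\Gamma'$ of $\Gamma$ such that every minimizing integral current $T$ with boundary $\Gamma'$ satisfies
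\[ \cH^{n-11}(\sing_*T)=0. \]
In particular, $\sing_*T=\emptyset$ when $n+1=12$.
\end{theorem}

\begin{theorem}[Homology minimizers]\label{thm:homology}
Let $(N^{n+1},g)$ be closed and oriented, $n+1\geq12$, and fix a nonzero class in $H_n(N,\mathbb Z)$. There are arbitrarily $C^\infty$-small perturbations $g'$ of $g$ such that every $g'$-minimizer $T$ in this class satisfies $\cH^{n-11}(\sing_*T)=0$.
\end{theorem}

To our knowledge, the quadratic cylinders are the only known nonflat minimizing hypercones in $\R^{12}$.

\begin{corollary}
In dimension $12$, every singular point of the minimizers above has a tangent cone that is not a quadratic cylinder. If no such minimizing cone exists in $\R^{12}$, the generic regularity conjecture holds in dimension $12$.
\end{corollary}

\begin{remark}[What is not proved]
These results fall short of the conjecture, even in dimension $12$. They say nothing about points outside $\sing_*T$, such as those modeled on a cone that is not strictly minimizing or that has a singular cross-section. For this reason they do not by themselves lower the bound of \cite{CMSW} for the whole singular set.
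\end{remark}

The proof has four main points.
\begin{enumerate}
\item[(i)] \textbf{Foliations.} As in \cite{CMS,CMS2,CMSW}, we take disjoint minimizers $\Sigma_t$ and weigh the dimension of their joint singular set against the H\"older exponent of $t$ on it. The covering argument parallels that of \cite{FROS}.
\item[(ii)] \textbf{Approximate symmetries.} In \cite{CMSW} the distance to the cone is linearized. Fast decay improves the H\"older exponent, and slow decay lowers the dimension. We apply this dichotomy to a different quantity, the failure of $\Sigma_t$ to be invariant under Killing fields pointing along the spine. It does not see perturbations that are constant along the spine, nor the curvature of the spine.
\item[(iii)] \textbf{Non-concentration.} Linearization requires estimates of the kind introduced by Simon \cite{Sim94} and developed by Sz\'ekelyhidi \cite{Sze}. We need them for two minimizers, neither of which is a cone, and we obtain them by a weighted blow-up argument.
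\item[(iv)] \textbf{Slow points.} Over a quadratic cone in $\R^8$ the leading Jacobi field may depend on just one spine variable. We then repeat (ii) in the remaining variables. This requires identifying the shape of $\Sigma_t$ at all smaller scales, for which we use the Liouville theorem of Edelen--Sz\'ekelyhidi \cite{ES}.
\end{enumerate}

\subsection{Organization}
Section \ref{sec:prelim} fixes notation and Section \ref{sec:nc} proves non-concentration. Section \ref{sec:rates} studies a single singular point, and Section \ref{sec:fol} a family of minimizers. The two theorems follow in Sections \ref{sec:plateau} and \ref{sec:homology}.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Minimizers and the regularity scale}
A \emph{minimizer} is the support of the boundary of a perimeter-minimizing set in a ball of $\R^{n+1}$ carrying a metric $g$. Its \emph{defect} on a set $U$ is $\|g-g_{\rm Euc}\|_{C^3(U)}$. Distances, normals $\nu$ and integrals are Euclidean. In a sequence of minimizers the balls exhaust $\R^{n+1}$ and the defects tend to zero on compact sets. \emph{Whenever an amplitude $\eta_j\to0$ is specified, the defects are assumed to be $o(\eta_j)$.} We pass to subsequences freely.

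Limits have multiplicity one and are \emph{entire}, that is, Euclidean minimizers in $\R^{n+1}$. An entire minimizer has connected regular set \cite{BG}. Two that meet without crossing coincide \cite{Sim87}.

For $X\in\R^{n+1}$, let $\varrho_\Sigma(X)$ be the supremum of those $s$ for which $\Sigma\cap B_s(X)$ is empty or smooth with second fundamental form at most $1/s$. We use the following facts.
\begin{enumerate}
\item[(R1)] $\varrho_\Sigma$ is $1$-Lipschitz, is at least $\dist(\cdot,\Sigma)$, and is continuous under convergence of minimizers.
\item[(R2)] If $Y\in\Sigma$ is a nearest point to $X$, then $\varrho_\Sigma(Y)\geq c|X-Y|$. Every ball $B_s$ centered on $\Sigma$ contains a point of $\Sigma$ with $\varrho_\Sigma\geq cs$.
\item[(R3)] For $q<7$, $\int_\Sigma\varrho_\Sigma^{-q}$ is locally bounded, uniformly in $\Sigma$ \cite{CN}.
\end{enumerate}
The first two follow from compactness and Allard's theorem; compare \cite[Lemma 2.4]{CMS}.

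\subsection{Closeness}
For a pair $\Sigma,\Sigma'$ and $X\in\Sigma\cup\Sigma'$ put
\[ h(X)=\dist(X,\Sigma)+\dist(X,\Sigma'),\qquad \varrho(X)=\max\{\varrho_\Sigma(X),\varrho_{\Sigma'}(X)\}, \]
so that $h\leq\varrho$, and let
\[ A(\Sigma,\Sigma')^2=\int_{\Sigma\cap B_1}\min\{h,1\}^2+\int_{\Sigma'\cap B_1}\min\{h,1\}^2. \]

Suppose $\Sigma_j$ and $\Sigma'_j$ converge to the same nonflat cone, so that $\varrho$ is locally bounded. We call them \emph{$\eta_j$-close} in an open set $U$ if, for some $N$, we have $h\varrho^N\leq C\eta_j$ on each compact subset of $U$.

Put $\lambda_j=\eta_j^{1/(N+1)}$. Closeness implies that the local Hausdorff distance is $O(\lambda_j)$. Such a Hausdorff bound implies, by Allard's theorem, that $\varrho_{\Sigma_j}+\lambda_j$ and $\varrho_{\Sigma'_j}+\lambda_j$ are comparable, and that $\Sigma'_j$ is a graph over $\Sigma_j$ where $\varrho\gg\lambda_j$. Hence closeness is transitive. Also, to verify it, it suffices to have the Hausdorff bound together with $\dist(\cdot,\Sigma'_j)\leq C\eta_j\varrho_{\Sigma_j}^{-N}$ on $\Sigma_j$, and the same with the roles reversed.

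\begin{lemma}\label{lem:close}
Let $\Sigma_j$ and $\Sigma'_j$ converge to the same nonflat cone.
\begin{enumerate}
\item[(a)] If $A(\Sigma_j,\Sigma'_j)\leq\eta_j$, they are $\eta_j$-close in $B_1$.
\item[(b)] Let $K_j$ be Euclidean Killing fields converging to a constant vector, with $\|K_j\cdot\nu\|_{L^2(\Sigma_j\cap B_1)}\leq\eta_j$. For $t<1$, the pair $(\Sigma_j,e^{-K_j}\Sigma_j)$ satisfies $h\varrho^{n/2}\leq C_t\eta_j$ at all points $X$ with $X,e^{K_j}X\in B_t$.
\item[(c)] Suppose $\Sigma_j,\Sigma'_j$ are disjoint minimizers for the same metric, at distance at most $\eta_j$ near some regular point of the cone. Then they are $\eta_j$-close in $\R^{n+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $s=\varrho(X)$. If $h\geq\eps s$ somewhere in $B_{cs}(X)$, the lower density bound gives $A\geq cs^{1+n/2}\geq ch(X)s^{n/2}$. Otherwise, for $\eps$ small, one surface is a graph over the other near $X$, and the interior $L^2$--$L^\infty$ estimate applies.

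(b) The function $K_j\cdot\nu$ solves the Jacobi equation up to an error $o(\eta_j)\varrho_{\Sigma_j}^{-2}$. So $|K_j\cdot\nu|\leq C\eta_j\varrho_{\Sigma_j}^{-n/2}$ locally in $B_1$. Let $\delta(s)$ be the distance to $\Sigma_j$ along a flow line starting on $\Sigma_j$. Since $\nabla K_j$ is antisymmetric, $\delta'$ is at most the value of $|K_j\cdot\nu|$ at a nearest point. By (R2), $\delta'\leq C\eta_j\delta^{-n/2}$. Thus $\delta\leq C\lambda_j$, where $N=n/2$. This is the Hausdorff bound, at all intermediate times. It follows that $\varrho_{\Sigma_j}+\lambda_j$ changes by a bounded factor along the flow line. Inserting this in the bound for $\delta'$ proves (b).

(c) There is a constant $M$ with the following property. For $X\in\reg\Sigma_j$ with $s=\varrho_{\Sigma_j}(X)$ small, some $X'\in\Sigma_j\cap B_{Ms}(X)$ has $\varrho_{\Sigma_j}(X')\geq2s$ and
\[ \dist(X,\Sigma'_j)\leq M\dist(X',\Sigma'_j). \]
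To see this, argue by contradiction and rescale by $s$. The limit has connected regular set and, by (R2), has a point with regularity scale greater than $2$. If the distance from that point to the second surface does not tend to zero, the inequality is trivial. If it does, the two limits coincide and the inequality is Harnack's.

Iterate until the regularity scale has a definite size, and use Harnack's inequality once more. This gives $\dist(\cdot,\Sigma'_j)\leq C\eta_j\varrho_{\Sigma_j}^{-N}$ on $\Sigma_j$. The same holds with the roles reversed, and the Hausdorff bound follows from (R2).
\end{proof}

\subsection{Nondegenerate cylinders}
Write $\cC=\cC_\circ\times\R^k$ with $\cC_\circ\subset\R^{\ell+1}$, $n=\ell+k$, $X=(x,y)$ and $r=|x|$. Let $r^{\gamma_i}\phi_i$ be the Jacobi fields on $\cC_\circ$ given by the eigenfunctions $\phi_i$ of the link, with $\gamma_i>-(\ell-2)/2$. Put $\alpha=-\gamma_1$ and $\psi=r^{-\alpha}\phi_1>0$.
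\begin{enumerate}
\item[(C1)] We have $\ell\geq7$ and $\alpha>1$. If $\ell=7$ then $2\leq\alpha<5/2$, and $\alpha=2$ exactly for quadratic cones \cite{Sims,Per}.
\item[(C2)] $\R^{\ell+1}$ is foliated by minimizers $H_t$, with $H_0=\cC_\circ$. For $t\neq0$, $H_t$ is smooth and asymptotic to the graph of $t\psi$, and it carries a positive Jacobi field comparable to $r^{-\alpha}$ \cite[Theorems 2.1, 3.2]{HS}.
\item[(C3)] Let $\cJ$ be the space of Jacobi fields $w$ on $\reg\cC\cap B_1$ with $w/r\in L^2_{\rm loc}(\cC\cap B_1)$. Every $w\in\cJ$ is an $L^2_{\rm loc}$-convergent sum of homogeneous fields $r^{\gamma_i}\phi_i\,Q(r^2,y)$. Here $Q$ is a polynomial determined by $Q(0,y)$, which can be any homogeneous polynomial. Fields of different degree or different $i$ are orthogonal on every $B_s$. See \cite{Sim94} and \cite[\S3]{CMSW}. The degrees form a discrete set $\Lambda$. We write $W_P$ for the field with $i=1$ and $Q(0,y)=P(y)$.
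\item[(C4)] If $\cC_\circ$ is quadratic, the $\gamma_i\leq1$ are $-\alpha,0,1$, and the last two come from translations and rotations \cite{SS}. For $\ell=8$ we have $\alpha=3-\sqrt2$, so all fields of degree $1$ in $\cJ$ are rotation fields. For $\ell=7$ we have $\Lambda\cap(-\infty,1]\subset\{-2,-1,0,1\}$, and the fields of degree $1$ orthogonal to the rotation fields are the $W_P$ with $P$ cubic.
\end{enumerate}

Strict stability gives $\int\zeta^2(|\nabla w|^2+w^2r^{-2})\leq C\int w^2|\nabla\zeta|^2$ for $w\in\cJ$ and cutoffs $\zeta$. Applied to difference quotients, this shows that $\partial_y$ preserves $\cJ$, with interior estimates.

If $w\geq0$ is defined on all of $\cC$ and is locally in $\cJ$, then $w$ is a multiple of $\psi$. Indeed, a homogeneous field $w'$ of degree $\gamma>-\alpha$ satisfies $|w'|\leq C|X|^{\gamma+\alpha}\psi$. So
\[ \Big|\int_{B_R}ww'\Big|\leq CR^{\gamma+\alpha}\int_{B_R}w\psi=O(R^{n+\gamma-\alpha})=o(R^{n+2\gamma}), \]
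and the coefficient of $w'$ in $w$ vanishes.

\section{Non-concentration}\label{sec:nc}

In this section and the next, $\ell\in\{7,8\}$ and $\alpha<5/2$. Fix $\beta\in(\alpha,5/2)$. Then $r^{-\beta}\phi_1$ is a strict supersolution of the Jacobi equation on $\cC$. Since $2\beta+2<7$, any Jacobi field that is $O(r^{-\beta})$ lies in $\cJ$.

\subsection{Models and tameness}
A \emph{model} is the empty set, a hyperplane, or a congruent copy of some $H_t\times\R^k$.

\begin{lemma}\label{lem:liouville}
Let $S=H_t\times\R^k$.
\begin{enumerate}
\item[(a)] Let $S'$ be an entire minimizer. If $\dist(\cdot,S)\leq C\varrho_S^{-\beta}$ on the part of $S'$ strictly on one side of $S$, then that part is empty.
\item[(b)] A Jacobi field $v$ on $\reg S$ with $|v|\leq C\varrho_S^{-\beta}$ vanishes.
\end{enumerate}
In particular, if a model and an entire minimizer satisfy $h\varrho^\beta\leq C$, they coincide.
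\end{lemma}

\begin{proof}
We have $\varrho_S\geq cr$. For (a), suppose the supremum $t_1$ of the leaf parameter on $S'$ exceeds $t$. By (C2) and $\beta>\alpha$, the parameter tends to $t$ as $r\to\infty$ on the part of $S'$ above $S$. So $t_1<\infty$, and $r$ is bounded along a maximizing sequence. After translating in $y$ and passing to a limit, $S'$ touches $H_{t_1}\times\R^k$ from one side and hence equals it. This violates the decay.

For (b) with $t\neq0$, the quotient of $v$ by the positive Jacobi field of (C2) tends to $0$ as $r\to\infty$. After translating in $y$ and passing to a limit, the supremum of its absolute value is attained, so it is zero by the maximum principle. For $t=0$, use the quotient by $r^{-\beta}\phi_1$, and use dilations as well as translations.

The last statement follows from (a). For the empty set or a hyperplane it holds because $\varrho=\infty$.
\end{proof}

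\begin{lemma}\label{lem:nobubble}
There is no sequence of pairs $(S_j,S'_j)$ with defects $o(a_j)$ such that $S_j$ converges to a model, $0\in S_j\cup S'_j$, $\varrho(0)=1$, $h(0)=a_j>0$, and $h\varrho^\beta\leq Ca_j$ on balls exhausting $\R^{n+1}$.
\end{lemma}

\begin{proof}
Since $a_j\leq1$, Lemma \ref{lem:liouville} shows that the two limits are the same model $S$. So $a_j\to0$. As $\varrho_S(0)=1$, $S$ is a copy of some $H_t\times\R^k$ and $0\in\reg S$. The graph function of $S'_j$ over $S_j$, divided by $a_j$, converges to a nonzero Jacobi field that contradicts Lemma \ref{lem:liouville}(b).
\end{proof}

A sequence $\Sigma_j\to\cC$ is \emph{$\eta_j$-tame} if every limit of $(\Sigma_j-X_j)/s_j$ is a model whenever $X_j\to X\in B_1$, $s_j\to0$ and $s_j^{1+\beta}\geq c\eta_j$. The constant sequence $\cC$ is tame for every $\eta_j$.

\begin{proposition}\label{prop:lin}
Let $\Sigma_j\to\cC$ be $\eta_j$-tame, and let $\Sigma'_j$ be $\eta_j$-close to it in $B_1$. Then $h\varrho^\beta\leq C\eta_j$ locally in $B_1$, and $\Sigma'_j$ is $\eta_j$-tame. The graph functions $u_j$ of $\Sigma'_j$ over $\Sigma_j$ satisfy $u_j/\eta_j\to v\in\cJ$ away from the spine. For $s<1$,
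\begin{equation}\label{eq:Alimit}
\eta_j^{-2}A(\Sigma_j/s,\Sigma'_j/s)^2\to2s^{-n-2}\int_{\cC\cap B_s}v^2.
\end{equation}
\end{proposition}

\begin{proof}
Fix $t<1$. Let $X_j$ maximize $h\varrho^\beta(t-|X|)^N$ in $\bar B_t$, and suppose the maximum is not $O(\eta_j)$. Since $h\varrho^N\leq C\eta_j$, we must have $s_j:=\varrho(X_j)=o(t-|X_j|)$. Put $a_j=h(X_j)/s_j$, so that $a_js_j^{1+\beta}\gg\eta_j$. By tameness, rescaling by $s_j$ about $X_j$ gives a sequence excluded by Lemma \ref{lem:nobubble}. This proves the bound.

The bound and Lemma \ref{lem:liouville} show that $\Sigma'_j$ is tame. Elliptic estimates give the limit $v$, which is $O(r^{-\beta})$. By (R3) the functions $(h/\eta_j)^2$ are uniformly integrable, which gives \eqref{eq:Alimit}.
\end{proof}

When $\Sigma_j=\cC$, gradient estimates also give $|z\cdot\nu|\leq C\eta_j\varrho_{\Sigma'_j}^{-\beta-1}$ on $\Sigma'_j$ for unit vectors $z\in\R^k$. (The bound is trivial where $\varrho^{1+\beta}\leq C\eta_j$.) Hence, by (R3),
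\begin{equation}\label{eq:normal}
z\cdot\nu/\eta_j\to-\partial_zv,\quad\text{with convergence of $L^2$ norms on $B_s$, $s<1$.}
\end{equation}

\subsection{A three-annulus lemma}
Let $\Lambda^*\subset\R$ be discrete. A sequence of positive functions $f_j$ of dyadic $s\leq1$ is \emph{linearizable with exponents $\Lambda^*$} if every subsequence has a further one along which, for $s<1$,
\[ \frac{f_j(s)^2}{f_j(1)^2}\to f(s)^2=\sum_{\mu\in\Lambda^*}a_\mu^2s^{2\mu},\qquad\sum a_\mu^2\leq1. \]
For instance, by Lemma \ref{lem:close}(a), \eqref{eq:Alimit} and (C3), the functions $A(\Sigma_j/s,\Sigma'_j/s)$ are linearizable with exponents $\Lambda-1$ if $\Sigma_j$ is tame at the amplitude $A(\Sigma_j,\Sigma'_j)\to0$.

\begin{lemma}\label{lem:three}
\begin{enumerate}
\item[(a)] If $f_j$ is linearizable and $\mu\notin\Lambda^*$, it is impossible that $f_j(\frac12)\geq2^{-\mu}f_j(1)$ and $f_j(\frac14)\leq2^{-\mu}f_j(\frac12)$ for all $j$.
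\item[(b)] Let $\eta(\rho)\geq\rho^{3/2}$ be a bounded function of small dyadic $\rho$. Suppose $\eta(s\rho_j)$ is linearizable whenever $\rho_j\to0$. Then $\eta(\rho/2)/\eta(\rho)\to2^{-\kappa}$ for some $\kappa\in\Lambda^*\cap[0,\frac32]$, and every limit $f$ is the single term $s^\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $f(s/2)^2\leq f(s)f(s/4)$, with equality only if $f$ has at most one term. In (a) we would have equality and $f=s^\mu$. In (b), part (a) shows that for small $\rho$ the ratio cannot cross a value $2^{-\mu}$, $\mu\notin\Lambda^*$, downward. So it converges. The bounds on $\eta$ give the range of $\kappa$, and the equality case identifies $f$.
\end{proof}

We call $\kappa$ the \emph{rate} of $\eta$. Note that $\eta(\rho)=\rho^{\kappa+o(1)}$.

\subsection{Smoothing by Hardt--Simon leaves}

\begin{lemma}\label{lem:leaf}
Let $\cC_\circ\subset\R^8$ be quadratic. Suppose $\Sigma_j$ is $\eta_j$-close to $\cC$ in $B_1$, with limit field $W_P$. Let $Y\in\R^k\cap B_1$ with $P(Y)\neq0$. If $Y_j\to Y$ and $s_j\to0$, then every limit of $(\Sigma_j-Y_j)/s_j$ is a model.
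\end{lemma}

\begin{proof}
Let $\bar Y_j$ be the projection of $Y_j$ to the spine, and put $A_j(s)=A(\cC,(\Sigma_j-\bar Y_j)/s)$. The expansion of $W_P$ about $Y$ begins with $P(Y)\psi$, which has degree $-2$. So
\begin{equation}\label{eq:grow}
A_j(s/2)\geq2^{5/2}A_j(s)
\end{equation}
holds at a fixed small scale $s_0$, for large $j$. Let $\lambda_j$ be the first smaller dyadic scale at which it fails. This exists because $A_j$ is bounded. By Lemma \ref{lem:three}(a), $A_j(2\lambda_j)$ stays away from zero, so $\lambda_j\to0$. Also $A_j(s)\leq C(\lambda_j/s)^{5/2}$ for $\lambda_j\leq s\leq s_0$. Thus $(\Sigma_j-\bar Y_j)/\lambda_j$ converges to an entire minimizer $S\neq\cC$ whose blow-down is $\cC$ and which satisfies \eqref{eq:grow} at all large scales.

By Proposition \ref{prop:lin}, the normalized blow-downs of $S$ converge to nonzero Jacobi fields on $\cC$. By \eqref{eq:grow} these have no component of degree above $-2$, so they are multiples of $\psi$. The sign is the same at consecutive large scales; say it is positive. Then the part $S^-$ of $S$ strictly on the negative side of $\cC$ satisfies $r=o(R)$ on $S^-\cap B_R$.

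We claim that $S^-$ is empty. Otherwise put $q=r^\beta\dist(\cdot,\cC)$ and $m(R)=\sup_{S^-\cap B_R}q\leq R^{1+\beta}$. Choose $R_i\to\infty$ with $m(2R_i)\leq Cm(R_i)$. Let $0\leq\chi\leq1$ be a smooth cutoff for $B_1$ in $B_2$, and let $X_i$ maximize $q(X)\chi(X/R_i)$ on $S^-$. Then $\chi(X_i/R_i)\geq1/C$ and $r(X_i)=o(R_i)$. Translate along the spine and rescale so that $X_i$ has $y=0$ and $r=1$. The normalized cutoff then tends to $1$ in $C^2_{\rm loc}$. Let $a_i=\dist(X_i,\cC)$.

If $a_i$ does not tend to $0$, the limit contradicts Lemma \ref{lem:liouville}(a). If $a_i\to0$, the level set of $q\chi$ through $X_i$ is locally the graph of $-a_i(r^{-\beta}+o(1))$ in $C^2$. Since $r^{-\beta}$ is a strict supersolution, its mean curvature vector points strictly toward $\cC$. But $S$ touches it from that side, which is impossible. This proves the claim.

By \cite[Theorem 1.1 and Remark 1.2]{ES}, an entire minimizer on one side of $\cC$, with density at infinity less than twice that of $\cC$, is some $H_t\times\R^k$. So $S=H_t\times\R^k$ with $t\neq0$.

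Finally, let $t_j=\max\{|Y_j-\bar Y_j|,s_j,\lambda_j\}$. Then $(\Sigma_j-\bar Y_j)/t_j$ converges to $\cC$ or to a dilate of $S$. If $s_j\geq ct_j$ we are done. If $s_j=o(t_j)$, this limit is smooth or empty near the limit of $(Y_j-\bar Y_j)/t_j$. We then obtain a hyperplane or the empty set.
\end{proof}

\section{Approximate symmetries}\label{sec:rates}

Fix a minimizing boundary $\Sigma$ in a Riemannian manifold and a point $p\in\sing_*\Sigma$. The set of tangent cones at $p$ is connected, so they are all rotations of one cylinder $\cC$. Use normal coordinates at $p$ and put $\Sigma_\rho=\Sigma/\rho$, with $\rho$ dyadic. Its defect is $O(\rho^2)$, which is negligible at amplitudes at least $\rho^{3/2}$.

\subsection{Slow points}
Suppose that $\cC$ is quadratic, and define
\[ E(\rho)^2=\rho^3+\min_{O\in SO(n+1)}A(O\cC,\Sigma_\rho)^2. \]
Given $\rho_j\to0$, rotate the optimal cylinder to $\cC$. By Proposition \ref{prop:lin}, $\Sigma_{\rho_j}$ is $E(\rho_j)$-tame and its normalized graph functions converge to some $W\in\cJ$. The optimal cylinder at scale $s\rho_j$ differs from $\cC$ by a rotation of size $O(E(\rho_j))$, and such rotations change $W$ by arbitrary rotation fields. So $E(s\rho_j)$ is linearizable with exponents $(\Lambda-1)\cup\{\frac32\}$, and the limit measures $W$ modulo rotation fields. Hence $E$ has a rate.

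If the rate is positive, the optimal cylinders converge at a power rate. The tangent cone is then unique and, by \eqref{eq:normal},
\begin{equation}\label{eq:fast}
\|z\cdot\nu\|_{L^2(\Sigma_\rho\cap B_1)}\leq C\rho^{c}|z|\qquad(z\in\R^k)
\end{equation}
for some $c>0$. If the rate is zero we call $p$ \emph{slow}. By (C4), $\ell=7$ in this case. After adjusting the rotations, every limit is $W=W_P$ with $P$ a nonzero cubic, which may depend on the sequence.

\subsection{Killing fields control the small scales}

\begin{proposition}\label{prop:killing}
Let $\Sigma_j=\Sigma_{\rho_j}\to\cC$ and $\rho_j^{3/2}\leq\eta_j\to0$. Let $K_{j,z}$ be Killing fields depending linearly on $z$ in a subspace $V\subset\R^k$, with
\[ K_{j,z}\to z,\qquad\|K_{j,z}\cdot\nu\|_{L^2(\Sigma_j\cap B_1)}\leq C\eta_j|z|. \]
Assume that either
\begin{enumerate}
\item[(i)] $\cC$ is the unique tangent cone at $p$ and $V=\R^k$, or
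\item[(ii)] $p$ is slow, $\dim V=k-1$, and the $K_{j,z}$ are constant vectors.
\end{enumerate}
Then $\Sigma_j$ is $\eta_j$-tame. Moreover $K_{j,z}\cdot\nu/\eta_j\to w_z\in\cJ$, and the squares of these functions are uniformly integrable on $B_s$ for $s<1$.
\end{proposition}

\begin{proof}
Write $g_z=e^{K_{j,z}}$ for $|z|\leq2$, and let $h_z,\varrho_z$ belong to the pair $(\Sigma_j,g_z^{-1}\Sigma_j)$. For $X_j\in B_1$, let $Y_j=g_{\zeta_j}X_j$ be the point nearest the origin among the $g_zX_j$. In case (i), $Y_j/|Y_j|$ is asymptotically orthogonal to $\R^k$, unless $Y_j=0$. In case (ii), $Y_j$ is orthogonal to the plane $V_j=\{K_{j,z}:z\in V\}$.

\emph{Step 1. Suppose that $h_z\varrho_z^\beta\leq C\tilde\eta_j$ in $B_{1/4}$ for $|z|\leq\frac14$. If $s_j\to0$ and $s_j^{1+\beta}\geq c\tilde\eta_j$, then every limit of $(\Sigma_j-Y_j)/s_j$ is a model.}

If $|Y_j|=O(s_j)$, the limit is a translated tangent cone. Otherwise choose dyadic $t_j\in[2|Y_j|,4|Y_j|)$. After a rotation in case (ii), $\Sigma_j/t_j\to\cC$ and $Y_j/t_j\to Y\neq0$. If $Y$ is off the spine, the limit is a hyperplane or empty. This is always so in case (i).

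In case (ii), let $W_P$ be the limit field of $\Sigma_j/t_j$, at amplitude $E_j=E(t_j\rho_j)$, and let $Y\in\R^k$. If $P(Y)\neq0$, apply Lemma \ref{lem:leaf}. If $P(Y)=0$, we claim that
\[ E_jt_j^{1+\beta}=O(\tilde\eta_j). \]
If not, short translations along $V_j$ move $\Sigma_j/t_j$ by $o(E_j)$ near the origin, away from the spine. The derivatives of $W_P$ along the spine are orthogonal to the translation fields. So $V_j$ converges to a hyperplane of $\R^k$ along which $P$ is constant. This hyperplane is orthogonal to $Y$. Thus $P$ is a nonzero multiple of $(Y\cdot y)^3$, contradicting $P(Y)=0$.

By the claim and Proposition \ref{prop:lin}, the pair $(\cC,\Sigma_j)$ satisfies $h\varrho^\beta\leq C\tilde\eta_j$ on a ball of radius $ct_j$ about $Y_j$. Lemma \ref{lem:liouville} now shows that the limit is a model.

\emph{Step 2. For $\frac34\leq t<1$, the quantity}
\[ h_z(X)\varrho_z(X)^\beta\Psi(X,z)^n,\qquad\Psi(X,z)=t-\max\{|X|,|g_zX|\}, \]
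\emph{is $O(\eta_j)$ on $\{\Psi\geq0\}$.}

Suppose not, and let $(X_j,z_j)$ be a maximum point. By Lemma \ref{lem:close}(b), $s_j:=\varrho_{z_j}(X_j)=o(\Psi(X_j,z_j))$. Put $\tilde\eta_j=h_{z_j}(X_j)s_j^\beta\gg\eta_j$. By maximality, Step 1 applies with this $\tilde\eta_j$.

Since $|Y_j|\leq|X_j|$, maximality also gives $h_z\varrho_z^\beta\leq C\tilde\eta_j$ on the ball of radius $\Psi(X_j,z_j)/2$ about $X_j$, for both $z=z_j$ and $z=\zeta_j$. The bound for $\zeta_j$, Step 1 and Lemma \ref{lem:liouville} show that $(\Sigma_j-X_j)/s_j$ converges to a model. The bound for $z_j$ then contradicts Lemma \ref{lem:nobubble}.

This proves Step 2. Tameness follows from Step 1 with $\tilde\eta_j=\eta_j$, by the same use of Lemma \ref{lem:liouville}.

\emph{Step 3. Convergence.} Fix a unit vector $z$ and write $K=K_{j,z}$. We claim that, locally in $B_1$,
\[ |K\cdot\nu|\leq C\eta_j\varrho_{\Sigma_j}^{-\beta-1}. \]
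Let $s=\varrho_{\Sigma_j}(X)$. We may assume $s^{1+\beta}\gg\eta_j$. For $0\leq\sigma\leq cs$, Step 2 shows that $g_{\sigma z}^{-1}\Sigma_j$ is a graph over $\Sigma_j$ near $X$, of height $O(\eta_js^{-\beta})$ and slope $O(\eta_js^{-\beta-1})$. So the signed distance from $g_{\sigma z}X$ to $\Sigma_j$ is $O(\eta_js^{-\beta})$, and its $\sigma$-derivative is $K\cdot\nu(X)+O(\eta_js^{-\beta-1})$. Integrating in $\sigma$ proves the claim.

Uniform integrability follows from (R3), and elliptic estimates give a limit Jacobi field $w_z$. By Step 2, the fields $v_\sigma=\int_0^\sigma w_z(\cdot+sz)\,ds$ are $O(r^{-\beta})$, uniformly for small $\sigma$. The identity
\[ \sigma w_z=v_\sigma-\int_0^\sigma\partial_zv_s\,ds \]
then shows that $w_z\in\cJ$.
\end{proof}

\subsection{Two excess functions}
First suppose that $\cC$ is the unique tangent cone at $p$. Let $\mathfrak m$ be the sum of the translations in $\R^{\ell+1}$ and a complement in $\mathfrak{so}(n+1)$ to the stabilizer of $\cC$. The map $M\mapsto M\cdot\nu_\cC$ takes $\mathfrak m$ isomorphically onto the space $\cG$ of translation and rotation fields. With $e_i$ the standard basis of $\R^k$, define
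\[ F(\rho)^2=\rho^3+\sum_{i=1}^k\min_{M\in\mathfrak m}\int_{\Sigma_\rho\cap B_1}\big((e_i+M)\cdot\nu\big)^2. \]
The optimal $M$ tend to zero with $\rho$, so Proposition \ref{prop:killing}(i) applies with $\eta_j=F(\rho_j)$. Since $\mathfrak m$ is invariant under dilations,
\[ \frac{F(s\rho_j)^2}{F(\rho_j)^2}\to a^2s^3+\sum_i\min_{G\in\cG}s^{-n}\int_{\cC\cap B_s}(w_{e_i}+G)^2 \]
for some $a$. So $F$ is linearizable with exponents $\Lambda\cup\{\frac32\}$.

Next suppose that $p$ is slow. Define
\[ D(\rho)^2=\rho^3+\min_{\dim V'=k-1}\int_{\Sigma_\rho\cap B_1}|\pi_{V'}\nu|^2, \]
where $V'$ ranges over subspaces of $\R^{n+1}$ and $\pi_{V'}$ is the orthogonal projection. The optimal planes converge to a hyperplane $V\subset\R^k$. By Proposition \ref{prop:killing}(ii), $\Sigma_{\rho_j}$ is $D(\rho_j)$-tame. Write $E_j=E(\rho_j)$ and let $W_P$ be the limit field. There are two cases.

If $P$ is not the cube of a linear form, \eqref{eq:normal} shows that $D(s\rho_j)/E_j$ tends to a positive constant. This constant is independent of $s$, because the derivatives of $W_P$ have degree $0$.

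If $P=cy_1^3$, then $D(\rho_j)=o(E_j)$, and the optimal planes at each scale $s\rho_j$ converge to $V=\{y_1=0\}$. Write those at scale $s\rho_j$ as graphs over those at scale $\rho_j$, with values in $\R^8\oplus\R e_1$. By \eqref{eq:normal}, for $\xi\in\R^8$ and $\theta\in\R$,
\[ (\xi+\theta E_j^{-1}e_1)\cdot\nu\to\xi\cdot\nu_\cC-\theta\,\partial_1W_P, \]
and the right side vanishes only if $(\xi,\theta)=0$. So the graphing maps have coefficients $(\xi,\theta)$ of size $O(D(\rho_j))$, and all such coefficients give admissible competitors. The limit formula for $F$ therefore holds for $D$, with $e_i$ a basis of $V$, and with $\cG$ now the span of the translation fields and $\partial_1W_P$.

Thus $D$ too is linearizable with exponents $\Lambda\cup\{\frac32\}$. Lemma \ref{lem:three} gives the following.

\begin{corollary}\label{cor:rate}
The functions $F$ and $D$ have a rate $\kappa\in(\Lambda\cup\{\frac32\})\cap[0,\frac32]$. If $\kappa<\frac32$, and if $P=cy_1^3$ in the case of $D$, then $w_z\in w^0_z+\cG$. Here $z\mapsto w^0_z$ is a nonzero linear map from $V$ to the fields of degree $\kappa$ orthogonal to $\cG$.
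\end{corollary}

\subsection{Unstable modes destroy the singularity}

\begin{lemma}\label{lem:unstable}
Let $\eta$ be one of $E,F,D$, and let $\rho_j\to0$ and $\eta(\rho_j)\leq N_j\to0$. Let $\Sigma'_j$ be minimizers that are $N_j$-close to $\Sigma_{\rho_j}$ in $B_{1/2}$, with limit field $v$. Suppose that $\Sigma'_j/s$ has defect $O(s^2\rho_j^2)$ for $s\leq1$, and that $\Theta_{\Sigma'_j}(0)\geq\Theta_\Sigma(p)$. Then $v$ has no homogeneous component of degree less than $1$.
\end{lemma}

\begin{proof}
Suppose it has one. Choose $\mu<0$ so that $[\mu,0)$ does not meet $\Lambda-1$, and put
\[ f_j(s)^2=A(\Sigma_{s\rho_j},\Sigma'_j/s)^2+\eta(s\rho_j)^2. \]
The rate $\kappa$ of $\eta$ is nonnegative. So by \eqref{eq:Alimit}, $f_j(s/2)>2^{-\mu}f_j(s)$ at a fixed small scale, for large $j$. Since $f_j$ is bounded, there is a first smaller dyadic scale $s_j$ at which this fails.

If $f_j(2s_j)\to0$, then $\Sigma_{2s_j\rho_j}$ is tame at that amplitude. So $s\mapsto f_j(2s_js)$ is linearizable with exponents $(\Lambda-1)\cup\{\kappa\}$, contradicting Lemma \ref{lem:three}(a).

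Otherwise $f_j(2s_j)\geq c$. The density hypothesis and the monotonicity formula show that both $\Sigma_{s_j\rho_j}$ and $\Sigma'_j/s_j$ converge to cones with vertex $0$. So $f_j(s_j)/f_j(2s_j)\to1$, whereas this ratio exceeds $2^{-\mu}>1$.
\end{proof}

\section{Minimizing foliations}\label{sec:fol}

\begin{theorem}\label{thm:fol}
Let $\cF$ be a family of pairwise disjoint hypersurfaces in a Riemannian $(n+1)$-manifold, $n\geq11$, each of which is locally a minimizing boundary. Let $\fT:\cF\to\R$ be bounded. Assume that for every $\Sigma\in\cF$ and every compact $Z\subset\reg\Sigma$ there is $c>0$ with
\begin{equation}\label{eq:L}
\dist(Z,\Sigma')\geq c\,|\fT(\Sigma')-\fT(\Sigma)|\qquad\text{for all }\Sigma'\in\cF.
\end{equation}
Then for almost every $t$, each $\Sigma\in\cF$ with $\fT(\Sigma)=t$ satisfies $\cH^{n-11}(\sing_*\Sigma)=0$.
\end{theorem}

Condition \eqref{eq:L} is weaker than the Lipschitz hypothesis of \cite[Theorem 1.4]{CMSW}. So along any family to which that theorem applies, both conclusions hold for almost every $t$.

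Fix $\Sigma\in\cF$ and $p\in\sing_*\Sigma$, with the notation of Section \ref{sec:rates}. For a fixed small $c_0$ and $\Sigma'\in\cF$, define the \emph{gap}
\[ G(\rho)=\dist\big(\{X\in\Sigma_\rho\cap\bar B_1:\varrho_{\Sigma_\rho}(X)\geq c_0\},\ \Sigma'_\rho\big). \]

\subsection{Separation}
The next lemma is the separation estimate of \cite{CMS,CMSW}. It needs no restriction on $\ell$ or $\alpha$.

\begin{lemma}\label{lem:sep}
For every $\eps>0$, if $\rho$ and $G(\rho)$ are small enough, then
\[ |\fT(\Sigma')-\fT(\Sigma)|\leq C\rho^{1+\alpha-\eps}G(\rho). \]
\end{lemma}

\begin{proof}
The first Dirichlet eigenvalues of a compact exhaustion of the regular part of the link of $\cC$ converge to the eigenvalue of $\psi$. So the estimate of Simon and Wang (\cite{Sim08,Wan}; see \cite[Appendix B]{CMS} and \cite[\S5]{CMSW}) holds with any exponent $\alpha'<\alpha$. With Harnack's inequality it says that every positive Jacobi field $u$ on $\reg\cC$ satisfies
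\[ \inf_{B_L\cap\{\varrho_\cC\geq c_0L\}}u\leq CL^{-\alpha'}\inf_{B_1\cap\{\varrho_\cC\geq c_0\}}u\qquad(L\geq1). \]
If $\rho$ and $G(\rho)$ tend to $0$, both surfaces converge to the same cylinder, and their normalized difference converges to such a $u$. So for a fixed large $L$ we have $G(L\rho)\leq L^{-1-\alpha+\eps}G(\rho)$ whenever $\rho$ and $G(\rho)$ are small. Iterate up to a fixed scale and apply \eqref{eq:L}.
\end{proof}

\subsection{Two singular points}
Let $\rho_j\to0$, and let $p_j\in\Sigma^j\in\cF$ have density at least $\Theta_\Sigma(p)$, with $p_j/\rho_j\to z$ and $|z|\leq\frac1{10}$. An entire minimizer that does not cross $\cC$ and has a point of density at least $\Theta_\cC(0)$ equals $\cC$, and that point lies on the spine \cite[Proposition 3.3]{CMS}. Hence
\begin{equation}\label{eq:spine}
\Sigma^j_{\rho_j}\to\cC,\qquad z\in\R^k,\qquad G_j:=G(\rho_j)\to0.
\end{equation}

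Now let $\ell\in\{7,8\}$ and $\alpha<5/2$, and consider three situations.
\begin{enumerate}
\item[(A)] The tangent cone is unique, $\eta=F$ and $V=\R^k$.
\item[(B)] The point $p$ is slow, $\eta=E$, $V=\R^k$, $K_{j,z}=z$ and $w_z=-\partial_zW_P$.
\item[(C)] The point $p$ is slow, $P=cy_1^3$, $\eta=D$ and $V=\{y_1=0\}$.
\end{enumerate}
In (A) and (C), $K_{j,z}$ and $w_z$ come from the optimal choices at scale $\rho_j$. Let $\cG_0$ be the span of the translation fields, together with $\partial_1W_P$ in (C).

\begin{proposition}\label{prop:two}
In each situation $z\in V$ and $G_j=O(\eta(\rho_j))$. Moreover, the components of degree less than $1$ of
\[ \int_0^1w_z(\cdot+sz)\,ds \]
lie in $\R\psi+\cG_0$. In (B) this implies $\partial_zP=0$.
\end{proposition}

\begin{proof}
The last sentence holds because the component of degree $0$ in (B) is $-W_{\partial_zP}$, which is orthogonal to the translation fields. We treat (A) and (B) first, so in (C) we may use that $z\in V$.

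Write $p_j/\rho_j=e^{K_{j,z_j}}(0)+\tau_j$, with $z_j\to z$, $\tau_j\perp V$ and $\tau_j\to0$. Decompose $\tau_j=\xi_j+\theta_je_1$ with $\xi_j\in\R^{\ell+1}$, where $\theta_j=0$ except in (C). Put
\[ N_j=\eta(\rho_j)+G_j+|\xi_j|+|\theta_j|E(\rho_j), \]
omitting the last term outside (C). Let $g_j=\tau_j+e^{K_{j,z_j}}$, a rigid motion.

Let $\Sigma'_j$ be $\Sigma^j$ written in normal coordinates at $p_j$ and rescaled by $\rho_j$. We choose the frame so that the change of coordinates is $g_j^{-1}+O(\rho_j^2)$. By Lemma \ref{lem:close}(b),(c), \eqref{eq:normal} and transitivity, $\Sigma'_j$ is $N_j$-close to $\Sigma_{\rho_j}$ in $B_{1/2}$.

Since $\eta$ has a rate, $\Sigma_{\rho_j}$ is $N_j$-tame on every fixed ball. By Lemma \ref{lem:close}(c) and Proposition \ref{prop:lin}, the graph function of $\Sigma^j_{\rho_j}$ over $\Sigma_{\rho_j}$, divided by $N_j$, converges to a field on all of $\cC$ that is locally in $\cJ$. It has one sign, so it equals $b\psi$. Here $b=0$ only if $G_j=o(N_j)$.

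Adding the displacements caused by $g_j$, we find that the limit field of $\Sigma'_j$ is
\[ v=b\psi-\xi\cdot\nu_\cC+\theta\,\partial_1W_P-a\int_0^1w_z(\cdot+sz)\,ds. \]
Here $\xi,\theta,a$ are the limits of $\xi_j/N_j$, $\theta_jE(\rho_j)/N_j$ and $\eta(\rho_j)/N_j$. The numbers $b,\xi,\theta,a$ do not all vanish. The first three terms are mutually orthogonal and have degree less than $1$.

By Lemma \ref{lem:unstable}, $v$ has no component of degree less than $1$. So $a>0$, and the remaining assertions follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fol}}
Say that $p$ has \emph{type $(m,s)$} if the points $p'$ on leaves of $\cF$ with density at least $\Theta_\Sigma(p)$ satisfy the following, for every $\eps>0$.
\begin{itemize}
\item For all small $\rho$, those in $B_{\rho/10}(p)$ can be covered by $C(n)\eps^{-m}$ balls of radius $\eps\rho$.
\item Near $p$ they satisfy $|\fT(p')-\fT(p)|\leq C_{p,\eps}|p'-p|^{s-\eps}$.
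\end{itemize}
The first property holds if, along a subsequence of any $\rho_j\to0$, all limits $z$ lie in an $m$-plane or in a quadric hypersurface of an $(m+1)$-plane. By \eqref{eq:spine} and Lemma \ref{lem:sep}, every point has type $(k,1+\alpha)$. If $G_j=O(\eta(\rho_j))$ along all sequences and $\eta$ has rate $\kappa$, we may take $s=1+\alpha+\kappa$.

We claim that every $p\in\sing_*\Sigma$ has a type with
\begin{equation}\label{eq:type}
m-s<n-11.
\end{equation}
If $\ell+\alpha>10$, the type $(k,1+\alpha)$ will do. Otherwise, by (C1), $\ell\in\{7,8\}$ and $\alpha<5/2$.

In (A) and (C), with $\kappa<\frac32$, use Corollary \ref{cor:rate} and expand
\begin{equation}\label{eq:taylor}
\int_0^1w^0_z(\cdot+sz)\,ds=w^0_z+\tfrac12\partial_zw^0_z+\cdots.
\end{equation}
The terms have degrees $\kappa,\kappa-1,\dots$. The space $\cG$ is invariant under translation along $V$, and its elements of degree less than $1$ form $\cG_0$. So Proposition \ref{prop:two} applies to \eqref{eq:taylor}. In particular, if $\kappa<1$ then $w^0_z=0$, and $z$ lies in a proper subspace of $V$.

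\emph{Case 1: $\cC_\circ$ is not a quadratic cone in $\R^8$.} Then $p$ is not slow, so its tangent cone is unique. Let $\kappa$ be the rate of $F$. If $\kappa<1$, then $p$ has type $(k-1,1+\alpha)$. If $\kappa\geq1$, it has type $(k,2+\alpha)$. In both cases $m-s=n-2-(\ell+\alpha)$, and $\ell+\alpha>9$ by (C1).

\emph{Case 2: $\cC_\circ\subset\R^8$ is quadratic and $p$ is not slow.} Here $k=n-7$ and $\alpha=2$. By \eqref{eq:fast} the rate $\kappa$ of $F$ is positive, so $\kappa\geq1$ by (C4). If $\kappa>1$, the type $(k,3+\kappa)$ satisfies \eqref{eq:type}.

If $\kappa=1$, then $w^0_{e_i}=W_{P_i}$ for cubics $P_i$ that are not all zero. The term of degree $0$ in \eqref{eq:taylor} is orthogonal to $\cG_0$, so it vanishes:
\[ \sum_{i,l}z_iz_l\,\partial_lP_i=0. \]
This is a nontrivial quadratic condition on $z$, because $\partial_lP_i+\partial_iP_l\equiv0$ for all $i,l$ would force the $P_i$ to be affine. So $p$ has type $(k-1,4)$.

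\emph{Case 3: $p$ is slow.} Let $\kappa$ be the rate of $D$. If $\kappa>0$, then $\kappa\geq1$ and every $P$ is a cube. By (C), $p$ has type $(k-1,4)$.

Suppose $\kappa=0$. Along a sequence for which $P$ is not a cube, (B) confines $z$ to the subspace $\{\partial_zP=0\}$, of dimension at most $k-2$. Along a sequence for which $P$ is a cube, (C) confines $z$ to a proper subspace of $V$. So $p$ has type $(k-2,3)$. This proves \eqref{eq:type}.

The densities of regular minimal cones form a countable set. Indeed the links form a separable space, on which area is locally constant by the \L ojasiewicz--Simon inequality \cite{Sim83}. So $\bigcup_\cF\sing_*\Sigma$ is a countable union of bounded sets $Z$, on each of which the density is constant and both properties above hold uniformly, for a fixed small $\eps$. Iterating the first property, we can arrange that for some $m',s'$ with $m'-s'<n-11$:
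\begin{itemize}
\item for small $\rho$, $Z$ is covered by $C\rho^{-m'}$ balls of radius $\rho$;
\item on the part of $Z$ in each ball, $\fT$ takes values in an interval of length $C\rho^{s'}$.
\end{itemize}
If $\mathcal N_\rho(t)$ counts the intervals containing $t$, then
\[ \int\rho^{n-11}\mathcal N_\rho(t)\,dt\leq C\rho^{n-11-m'+s'}\to0. \]
By Fatou's lemma, $\cH^{n-11}(Z\cap\{\fT=t\})=0$ for almost every $t$. \qed

\section{Theorem \ref{thm:plateau}: the Plateau problem}\label{sec:plateau}

By \cite[Theorem 1.1]{CMSW}, after a first perturbation there is a minimizer of multiplicity one, smooth up to its boundary. Remove from it a thin tubular neighborhood $U$ of the boundary. By \cite[Lemma A.3]{CMS}, what remains is a uniquely minimizing current $T$ with boundary $\Gamma_0\subset\partial U$. Move $\Gamma_0$ inside $\partial U$ at unit speed toward the positive side of $T$, obtaining $\Gamma_t$.

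For small $t$, every minimizer with boundary $\Gamma_t$ is close to $T$ and splits into minimizers near the components of $T$. So we may assume that $T$ is connected. As shown in \cite[Lemmas 2.8 and 4.6 and the proof of Lemma 4.3]{CMS}, these minimizers are then connected and have multiplicity one. They are uniformly smooth and transverse to $\partial U$ near the boundary, and they are disjoint for different $t$.

For each small $t$ choose a minimizer $\Sigma_t$, taking one that violates the conclusion if there is any. The distance between $\Sigma_t$ and $\Sigma_{t'}$ is attained with one point on a boundary. Indeed, if it is attained at two interior points, the strong maximum principle shows that the surfaces are translates of each other. So this distance is at least $c|t-t'|$.

Thus \eqref{eq:L} holds in $\R^{n+1}\setminus\bar U$ with $\fT(\Sigma_t)=t$. By Theorem \ref{thm:fol} we may take $\Gamma'=\Gamma_t$ for almost every small $t$. \qed

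\section{Theorem \ref{thm:homology}: homology minimizers}\label{sec:homology}

\emph{Reduction to a local problem.} Let $T$ be a minimizer. Multiply $g$ by a conformal factor close to $1$ that equals $1$ on $\spt T$ and exceeds $1$ elsewhere. Then all minimizers are supported in $\spt T$.

Each component $\Sigma$ of $\spt T$ bounds a set $\Omega$ in some neighborhood $\breve N$ of $\Sigma$ \cite[Lemma 5.7]{CMS}. This $\Omega$ uniquely minimizes perimeter among the sets that agree with it outside a fixed compact neighborhood of $\Sigma$. For $g'$ near $g$, a $g'$-minimizer is close to one supported in $\spt T$. By the decomposition into boundaries \cite[27.6]{GMT}, its part in $\breve N$ is a sum of solutions of this local problem for $g'$. So it suffices to treat the local problem for each component.

\emph{A monotone family.} Fix a small ball $B$ about a regular point of $\Sigma$, and a function $0\leq\zeta\in C_c^\infty(B)$ that is positive at that point. For small $t>0$, let $\Omega_t$ minimize
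\[ \operatorname{Per}(\Omega')-t\int_{\Omega'}\zeta \]
in the same class of sets. As $t\to0$, $\Sigma_t=\partial\Omega_t$ converges to $\Sigma$. So it is connected, and in $B$ it is a graph that is small in $C^\infty$.

Let $t<t'$. Comparing with $\Omega_t\cap\Omega_{t'}$ and $\Omega_t\cup\Omega_{t'}$ shows that $\int_{\Omega_t\setminus\Omega_{t'}}\zeta=0$, and that the intersection is again a minimizer for $t$. By unique continuation $\Omega_t\subset\Omega_{t'}$. By the strong maximum principle $\Sigma_t$ and $\Sigma_{t'}$ are disjoint.

Where $\Sigma_{t'}$ is a graph over $\Sigma_t$, its height is a positive solution of a linear elliptic equation with source term comparable to $(t'-t)\zeta$. The weak Harnack inequality on the connected set $\reg\Sigma_t$ therefore gives \eqref{eq:L}. Theorem \ref{thm:fol}, applied in $\breve N\setminus\spt\zeta$, shows that $\cH^{n-11}(\sing_*\Sigma_t)=0$ for almost every small $t$.

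\emph{The new metric.} Fix such a $t$. Let $\sigma$ be the signed distance to $\Sigma_t$ in $B$, positive outside $\Omega_t$. Let $0\leq\tilde\zeta\in C_c^\infty(B)$ equal $1$ near $\spt\zeta$, and put
\[ g'=(1-t\zeta\sigma+\eps\tilde\zeta\sigma^2)^{2/n}g. \]
Let $\Omega'$ solve the local problem for $g'$. If $t$ and $\eps$ are small, then in $B$ its boundary is the graph over $\Sigma_t$ of a function $f$ that is small in $C^2$. The quantities $\int_{\partial\Omega'}\zeta\sigma$ and $\int_{\Omega'}\zeta-\int_{\Omega_t}\zeta$ differ by at most
\[ C\int_{\{\tilde\zeta=1\}}f^2+C\int\zeta|f||\nabla f|^2\leq C\int_{\{\tilde\zeta=1\}}f^2, \]
where the last step is an integration by parts. The minimality of $\Omega_t$ now gives
\[ \operatorname{Per}_{g'}(\Omega')\geq\operatorname{Per}_{g'}(\Omega_t)+(c\eps-Ct)\int_{\{\tilde\zeta=1\}}f^2. \]
Take $t\ll\eps$. Then $\Omega_t$ is a minimizer for $g'$, and $f$ vanishes on an open set. By unique continuation $\Omega'=\Omega_t$. Since $g'=g$ near $\sing\Sigma_t$, and $g'\to g$ smoothly as $\eps\to0$, the theorem follows. \qed

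\end{document}
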